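\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hl}{\hat\ell}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\LE}{LE}

\begin{document}

\title{\textbf{Closed trajectories of the Manhattan pinball\\ at every positive mirror density}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Manhattan pinball, a light ray travels along the alternating one-way streets of the square lattice and turns at mirrors placed independently with probability $p$. It is conjectured that for every $p>0$ all trajectories are almost surely closed. This was known only for $p>1/2-\varepsilon$. We prove the conjecture. If infinite trajectories existed, they would scale to Brownian motion, and two switching arguments would force their diffusivity both to diverge and to stay bounded. As an application, the density of states of the associated quantum network model vanishes at zero energy for every $p>0$.

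\medskip\noindent
\textbf{Keywords}: mirror model, localization, loop erasure, negative correlation, network model\\
\textbf{Classifications}: 60K35, 60K37, 60F17, 82B44
\end{abstract}

\section{Introduction}

Mirror models describe deterministic motion in a frozen random environment. In the Manhattan pinball, the rows and columns of $\Z^2$ are one-way streets of alternating directions, and each vertex carries a mirror with probability $p$. A ray goes straight at an empty vertex and turns at a mirror. Beamond, Cardy and Chalker \cite{BCC} showed that this model gives exact disorder averages for a quantum network in symmetry class C. They and Beamond, Owczarek and Cardy \cite{BOC} predicted that the ray is localized however small $p>0$ is. The problem of proving that all trajectories are closed is discussed by Cardy \cite{Cardy}, Spencer \cite{Spencer} and Grimmett \cite{Grimmett}.

For $p>1/2$ the mirrors percolate and enclose the ray \cite{BOC}. Li \cite{Li} used an enhancement argument to reach $p>1/2-\varepsilon$ for some $\varepsilon>0$. Confinement on cylinders was studied by Li \cite{LiCyl} and Ryan \cite{Ryan}. Recently Gu and Hao \cite{GH} found a finite-size criterion for confinement in the plane, but their computations leave even $p=2/5$ undecided. When $p$ is small, the mirrors form no barriers, and the predicted confinement length is exponential in a power of $1/p$ \cite{BOC}.

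We prove that for every $0<p\le 1$,
\begin{equation}
P(\text{every trajectory is closed})=1.
\end{equation}
The proof is by contradiction. If there is an infinite trajectory, then there are infinitely many (Theorem \ref{number}). A large box can then shuffle many of them. This makes the future of a trajectory forget its past and leads to an invariance principle (Theorem \ref{clt}). Let $K(R)$ be the diffusivity at scale $R$, that is, $R^2$ divided by the time needed to travel a distance $R$. We show that a trajectory closes at scale $R$ with probability at least $c/K(R)$, so that
\begin{equation}\label{intro1}
\sum_{j}\frac{1}{K(2^j)}<\infty
\end{equation}
(Theorem \ref{summable}). We also show that the total variation of $\log\log K$ is, up to bounded errors, controlled by the same sum. Hence $K$ is bounded (Theorem \ref{bounded}), which contradicts \eqref{intro1}.

Two tools come from earlier work. The first is a negative correlation inequality for networks of independent switches. It is Lemma 2.1 of Klippel \cite{Klippel}, who adapted it from work on the Heisenberg ferromagnet cited there, and we reproduce his entropy proof. The second is Fomin's involution \cite{Fomin}, which exchanges the ends of two paths at a point selected by loop erasure \cite{Lawler}. We verify that it applies to trajectories in a common environment. In addition, Lemma \ref{ergodic} is an indistinguishability statement in the spirit of Lyons and Schramm \cite{LS}, and the insertion of a local uniform permutation also appears in \cite{Klippel}.

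The last section gives a consequence for the quantum model. Our result is qualitative. We do not prove the stronger prediction that the diameter of a trajectory has an exponential tail.

\section{Definitions of trajectories and boxes}

This section fixes the model, states the main theorem, and collects the symmetries we use.

\begin{definition}
Direct row $y$ of $\Z^2$ to the east if $y$ is odd and to the west if $y$ is even. Direct column $x$ to the north if $x$ is even and to the south if $x$ is odd. Let $(\omega_v)_{v\in\Z^2}$ be independent Bernoulli variables with parameter $p$. The successor of an edge with head $v$ is the outgoing edge at $v$ that is parallel to it if $\omega_v=0$, and perpendicular to it if $\omega_v=1$. The orbits of the successor map are called trajectories.
\end{definition}

The successor map is a bijection, so a trajectory is either closed or doubly infinite.

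\begin{theorem}\label{main}
For every $0<p\le1$, almost surely every trajectory is closed.
\end{theorem}

If $p=1$, every trajectory runs around a face. We therefore fix $0<p<1$. The positive constants $c,C$ may depend on $p$ and may change from line to line.

The position of an edge is its midpoint. A \emph{path} is a portion of a trajectory that begins and ends at midpoints of edges and does not overlap itself. Each vertex is passed exactly twice by the trajectories. Thus a vertex shared by two non-overlapping paths is passed once by each and by no further path. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the supremum norm.

\begin{definition}
A box is a set $(a,b)+\{0,\dots,m-1\}^2$ with $m$ and $a-b$ even. The edges entering it are its in-ports, and the edges leaving it are its out-ports. For real $R\ge1$, let $\Lambda_R$ be the box $\{v\in\Z^2:\|v-o\|\le R\}$, where $o=(\frac12,\frac12)$.
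\end{definition}

We use two facts repeatedly.
\begin{itemize}
\item[(S1)] The model is invariant under translations by $2\Z^2$ and under quarter turns about the centre of a box. Reflection in the vertical axis of a box reverses all directions. So every statement below has a time-reversed version.
\item[(S2)] The outermost vertices of a box form a directed cycle. Hence any in-port can be joined to any out-port by a suitable configuration in the box. Every such configuration has positive probability.
\end{itemize}

Let $e_0$ be uniform among the eight edges with tails in $\{0,1\}^2$, independently of $\omega$. Let $(X_n)_{n\in\Z}$ be the successive positions along its trajectory, with $X_0$ the position of $e_0$. Let $\Theta$ replace $e_0$ by its successor and then recentre by a translation in $2\Z^2$. By (S1), $\Theta$ is invertible and preserves the law of $(\omega,e_0)$. In particular $X$ has stationary increments. Put
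\[
\I=\{\text{the trajectory of $e_0$ is infinite}\},\qquad \rho=P(\I).
\]
Theorem \ref{main} asserts that $\rho=0$.

\section{Negative correlation and path switching}

In this section we prove the two general tools.

A \emph{network} is a finite collection of switches, each with two inputs and two outputs. The switches independently choose one of the two ways of joining their inputs to their outputs, with arbitrary probabilities. Some outputs are wired to inputs in a one-to-one way, and cycles are allowed. The remaining inputs are sources and the remaining outputs are sinks.

\begin{lemma}[Klippel \cite{Klippel}]\label{nc}
Let $\sigma_1,\dots,\sigma_k$ be the sinks reached from $k$ distinct sources. For every nonnegative function $f$ on the sinks,
\[
E\prod_{i}f(\sigma_i)\le\prod_i Ef(\sigma_i).
\]
\end{lemma}

\begin{proof}
We may assume that $f>0$ and that no switch is deterministic. Let $Z$ be the left side, and let $Q$ have density $Z^{-1}\prod_if(\sigma_i)$ with respect to $P$. Let $\gamma_i$ be the path from the $i$-th source, and let $H_i$ be the relative entropy of its law under $Q$ with respect to its law under $P$. Then
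\[
H(Q|P)=\sum_iE_Q\log f(\sigma_i)-\log Z,\qquad E_Q\log f(\sigma_i)\le H_i+\log Ef(\sigma_i).
\]
It suffices to prove $\sum_iH_i\le H(Q|P)$. By the chain rule, this follows if $H_i\le H_i'$, where $H_i'$ is the conditional relative entropy of $\gamma_i$ given $\Gamma=(\gamma_1,\dots,\gamma_{i-1})$.

Let $\eta$ range over the possible initial parts of $\gamma_i$ that end on first arriving at some switch $x=x(\eta)$. Let $E_\eta$ be the event that $\gamma_i$ begins with $\eta$. For an event $A$, let $k_x(A)$ be the relative entropy of the state of $x$ under $Q(\cdot|A)$ with respect to its law under $P$. Revealing $\gamma_i$ step by step gives
\[
H_i=\sum_\eta Q(E_\eta)k_x(E_\eta),\qquad
H_i'=\sum_\eta\sum_{g\not\ni x}Q(E_\eta,\Gamma=g)\,k_x(E_\eta\cap\{\Gamma=g\}).
\]
On the event $G=E_\eta\cap\{x\in\Gamma\}$, changing the state of $x$ exchanges the ends of $\gamma_i$ and one earlier path. This preserves both $G$ and the density of $Q$, so $k_x(G)=0$. Convexity of relative entropy now gives $H_i\le H_i'$.
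\end{proof}

\begin{corollary}\label{var}
For every real function $f$ on the sinks and $i\ne j$,
\[
\Cov(f(\sigma_i),f(\sigma_j))\le0,\qquad \Var\sum_if(\sigma_i)\le E\sum_if(\sigma_i)^2.
\]
If $A$ is the number of $\sigma_i$ in a given set, then $P(A\le EA/2)\le e^{-EA/8}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{nc} to two sources and to $f$ plus a large constant. The last assertion is the usual Chernoff bound.
\end{proof}

\begin{remark}
We apply these results to paths started at given edges and stopped at given edges, possibly after fixing the states of some vertices. We may also stop paths at independently marked edges, since a mark is a switch with an unused source and an extra sink. In infinite volume we add a distant boundary on which $f=0$ (or $f=1$ in Lemma \ref{nc}) and use dominated convergence.
\end{remark}

\begin{definition}
Let $V$ be a set of vertices and $\alpha$ a finite path. Follow $\alpha$, and whenever it arrives at a vertex of $V$ lying on the part retained so far, erase the loop just formed. The resulting lattice path, which has the same endpoints as $\alpha$, is denoted by $\LE_V(\alpha)$.
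\end{definition}

\begin{lemma}[Fomin's involution]\label{switch}
Let $\alpha,\beta$ be non-overlapping finite paths, started at two given edges and stopped on a given set of edges. Suppose that $\LE_V(\alpha)$ and $\beta$ share a vertex of $V$, and let $x$ be the first such vertex along $\LE_V(\alpha)$. Changing $\omega_x$ exchanges the parts of $\alpha$ and $\beta$ after $x$. The new pair satisfies the same hypothesis, with the same $x$.
\end{lemma}

\begin{proof}
Each path passes $x$ once, which gives the first assertion. Let $\eta$ be the part of $\LE_V(\alpha)$ up to $x$. It is the loop erasure of the part of $\alpha$ up to $x$. The rest of $\alpha$ avoids $V\cap\eta$, since otherwise $x$ would be erased. By the choice of $x$, the path $\beta$ avoids $(V\cap\eta)\setminus\{x\}$. Hence the loop erasure of the new first path begins with $\eta$, and the new second path meets $V\cap\eta$ exactly at $x$.
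\end{proof}

We call this operation \emph{switching}. It is an involution, it changes probabilities by a bounded factor, and it affects no path that does not overlap $\alpha$ or $\beta$.

\section{Number of infinite trajectories}

Here we exclude a finite positive number of infinite trajectories, and then prove an ergodicity lemma.

\begin{theorem}\label{number}
If $\rho>0$, then almost surely there are infinitely many infinite trajectories.
\end{theorem}

\begin{proof}
Their number is almost surely constant, by ergodicity under translations. Suppose it is finite and positive, and let $\varepsilon>0$. Choose $A=\Lambda_r$ and then $A^+=\Lambda_{r'}$, with $r'>r$, so that the following holds with probability at least $1-\varepsilon$: every infinite trajectory meets $A$, and no trajectory goes from $A$ out of $A^+$ and back to $A$. Let $B,B^+$ be the translates of $A,A^+$ by a large vector $w\in4\Z^2$.

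Let $G$ be the event that some path goes from $A^+$ to $B^+$, and let $G'$ be the event that some path goes from $B^+$ to $A^+$. Both are independent of the $\sigma$-field $\F$ of the states in $A^+\cup B^+$. On $G\cap G'$, (S2) allows us to rewire the two boxes so that a closed trajectory meets both. Such a trajectory exists with probability tending to $0$ as $|w|\to\infty$. So $P(G\cap G')\le\varepsilon$ for large $w$. Also $P(G\cup G')\ge1-2\varepsilon$, and $P(G)=P(G')$ by a half turn. Hence $P(G)=\frac12+O(\varepsilon)$.

Choose, as a function of $\F$, an out-port $a$ of $A$ whose path leaves $A^+$ before returning to $A$. If there is none, choose $a$ arbitrarily. Choose $b$ in the same way for $B$. Stop paths when they enter $A\cup B$. Give a path the value $1$ if it ends in $A$, the value $-1$ if it ends in $B$, and the value $0$ if it never ends. Let $f_a,f_b$ be the values for $a$ and $b$.

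Outside an event of probability $3\varepsilon$, exactly one of $G,G'$ occurs, and $a$ and $b$ are the last exits from $A$ and $B$ of infinite trajectories that meet both boxes. In that case
\[
f_a=-\one_G,\qquad f_b=1-\one_G.
\]
Therefore $E\Cov(f_a,f_b|\F)=\frac14+O(\varepsilon)$. This contradicts Corollary \ref{var}.
\end{proof}

\begin{lemma}\label{ergodic}
If $\rho>0$, then $\Theta$ is ergodic under $P(\cdot|\I)$.
\end{lemma}

\begin{proof}
Otherwise some bounded local function has a Birkhoff average that is not constant on $\I$. By ergodicity under translations, there are then almost surely two infinite trajectories with different averages. With positive probability both meet a fixed box. By (S2), we can join the first entrance of one to the last exit of the other. Thus, with positive probability, some trajectory has different forward and backward averages. This contradicts Birkhoff's theorem.
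\end{proof}

\section{Invariance principle for infinite trajectories}

\emph{From here to the end of Section \ref{growth}, we assume that $\rho>0$.} For $t\ge1$ put
\[
\ell(t)=E\max_{0\le n\le t}|X_n-X_0|.
\]
This function is nondecreasing, and subadditive on the integers. An infinite trajectory does not repeat edges, so $\ell(t)\ge c\sqrt t$.

\begin{theorem}\label{clt}
The following statements hold.\\
(i) $E\max_{0\le n\le t}|X_n-X_0|^8\le C\ell(t)^8$ for all $t\ge1$.\\
(ii) $\ell(2^{k+1})/\ell(2^k)\to\sqrt2$.\\
(iii) Given $\I$, the linearly interpolated process $((X_{s2^k}-X_0)/\ell(2^k))_{s\in\R}$ converges in law to a nondegenerate isotropic two-sided Brownian motion.
\end{theorem}

Until (ii) is proved, we work with the envelope
\[
\hl(t)=\max_{1\le2^k\le t}(t/2^k)^{1/4}\ell(2^k).
\]
It satisfies $\ell\le2\hl$ and $\hl(s)\le(s/t)^{1/4}\hl(t)$ for $1\le s\le t$. The proof of the theorem needs two lemmas.

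\subsection{Boxes that shuffle trajectories}

Let $m\ge4$ be even and $Q_0=\{0,\dots,m-1\}^2$. Call the $m/2$ in-ports on its west side \emph{inputs}.

\begin{lemma}\label{mixer}
There are $m/2$ out-ports of $Q_0$, called outputs, with the following properties. They include all but one of the out-ports on the east side. For every bijection $\pi$ from inputs to outputs, some configuration $\omega^\pi$ in $Q_0$ joins each input $i$ to $\pi(i)$. The paths across $Q_0$ from the other in-ports do not depend on $\pi$.
\end{lemma}

\begin{proof}
First put mirrors exactly on rows $0$ and $m-1$. For $0\le k<m/2$, columns $2k$ and $2k+1$ then form a closed trajectory $L_k$. The inputs lie on the odd rows. For odd $y\le m-3$, the path from input $y$ goes straight across and meets $L_k$ at $(2k,y)$. The path from input $m-1$ meets $L_0$ at $(0,m-1)$ and leaves to the north. Take the ends of these paths as outputs.

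Changing the states at two of these meeting points on the same $L_k$ exchanges the continuations of the two paths concerned. It affects no other path across the box. Use $L_0$, if necessary, to send the desired input to the northern output. The remaining $m/2-1$ loops suffice to realize any permutation of the other rows as a product of transpositions.
\end{proof}

We call $Q_0$ a \emph{west mixer} if its configuration is $\omega^\pi$ with $\pi$ uniform. Mixers for the other three sides are obtained by rotation.

Fix everything outside $Q_0$, including any edges at which paths are to be stopped. The path from an output, up to its first arrival at an input, does not depend on $\pi$. Call the output \emph{free} if this path never arrives at an input. Permuting the free outputs preserves the law of $\pi$, so we have the following property.
\begin{itemize}
\item[(M)] If no path from an output arrives at the input $i$, then the last output on the path from $i$ is uniform among the free outputs.
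\end{itemize}

Let $N_m$ be the expected number of outputs whose trajectories never return to $Q_0$. By rotation invariance, $N_m+1$ is at least a quarter of the expected number of infinite trajectories meeting $Q_0$. Theorem \ref{number} gives
\begin{equation}\label{Nm}
N_m\to\infty\qquad(m\to\infty).
\end{equation}

\subsection{Moments of the displacement}

\begin{lemma}\label{moment}
For all $t\ge1$, we have $E\max_{0\le n\le t}|X_n-X_0|^8\le C\hl(t)^8$.
\end{lemma}

\begin{proof}
We choose $m$ in Step 5. In this proof, $C_0$ denotes constants independent of $m$, while $C$ may depend on $m$.

Tile $\Z^2$ by the boxes $Q_z=mz+Q_0$. Every configuration in a box has positive probability. So for small $\delta>0$ we can generate the boxes independently in such a way that, for each of the four sides, a box is labelled with that side with probability $\delta$ and is then a mixer for that side. Independently, declare each box a \emph{trap} with probability $h\le1/2$.

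The \emph{trace} of a path $\gamma$ is the set of $z$ such that $Q_z$ contains an endpoint of one of its edges. Let $d(\gamma)$ be the diameter of the trace in the supremum norm. For an integer $R\ge1$, we say that $\gamma$ \emph{reaches $R$} if its trace contains some $z$ with $\|z\|\ge R$.

For an out-port $a$ of $Q_0$, let $\gamma_a$ be the path from $a$ until it enters a trap or $Q_0$. The number of boxes it visits is dominated by a geometric variable with mean $1/h$. Let $A_R$ be the number of $\gamma_a$ that reach $R$, and let $A_R^*$ be the corresponding number for the backward paths from the in-ports. Put
\[
D(h)=E\sum_ad(\gamma_a)^8,\qquad T_h(R)=EA_R.
\]
Then $\sum_RR^7T_h(R)\le D(h)$.

\emph{Step 1: two long paths are unlikely.} By Lemma \ref{nc}, applied given the traps,
\[
P(A_R\ge2)\le E\big[E(A_R|\text{traps})^2\big].
\]
The right side counts pairs of paths in two independent mirror configurations with common traps. Suppose two such paths must cross the sets of boxes $S$ and $S'$ before reaching $R$. They both avoid the traps with probability $(1-h)^{|S\cup S'|}\le(1-h/2)^{|S|+|S'|}$. Hence
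\begin{equation}\label{two}
P(A_R^*\ge2)=P(A_R\ge2)\le T_{h/2}(R)^2.
\end{equation}

\emph{Step 2: a differential inequality.} Condition $Q_0$ not to be a trap. A \emph{piece} is a path from one trap to the next that passes through $Q_0$. There are at most $2m$ pieces. Outside $Q_0$, a piece consists of an initial part, some excursions from $Q_0$ to itself, and a final part. Russo's formula, followed by translating the pivotal box to the origin, gives
\[
hD'(h)=E\sum_{\text{pieces}}\big(d(\text{initial part})^8-d(\text{piece})^8\big).
\]
The geometric tail justifies the differentiation. Excursions and final parts are among the $\gamma_a$, so
\[
-(hD)'\le E\sum_{\text{pieces}}\Big(d(\text{piece})^8-\sum_{\text{parts}}d(\text{part})^8\Big).
\]
By (S1), the expected sum of $d^8$ over all parts is at most $2D$. The diameter of a piece is at most the sum of the two largest diameters of its parts. This first gives $-(hD)'\le2^8D$, and hence
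\begin{equation}\label{doubling}
D(h/2)\le C_0D(h).
\end{equation}

Split each piece at its first entrance into $Q_0$. Let $W(R)$ be the expected number of pieces for which both halves reach $R$. If two parts of a piece reach $R$, then either both halves do, or $A_R\ge2$. Using $(a+b)^8\le\frac98a^8+C_0b^8$ and \eqref{two}, we obtain
\begin{equation}\label{diff}
-(hD)'\le\tfrac14D+C_0\sum_RR^7\big(W(R)+2mT_{h/2}(R)^2\big).
\end{equation}

\emph{Step 3: reduction to mixers.} Let $W^\circ(R)$ be defined like $W(R)$, counting only pieces for which $Q_0$ is labelled with the side of their first entrance.

Explore $\gamma_a$ and list its boxes in order of first entrance. Let $g_j=1$ if the $j$-th box is labelled with the side through which it is first entered, and $g_j=0$ otherwise. Given the earlier exploration, $g_j=1$ with probability $\delta$. Let $\Delta_a$ be the maximum of $\sum_{j\in J}(\delta/2-g_j)$ over all intervals $J$ of indices, including the empty one. Since $Ee^{\delta/2-g_j}\le1$, the maximal inequality and a union bound over the first index give $P(\Delta_a\ge\lambda)\le e^{-\lambda}/h$. Taking $\lambda=h^{-1/2}$ and using the geometric tail, we get
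\begin{equation}\label{deficit}
E\sum_a\Delta_ad(\gamma_a)^8\le h^{-1/2}D+C.
\end{equation}

Consider the indices $j$ for which both halves of $\gamma_a$, split at the first entrance into the $j$-th box, have diameter at least $R$. They form an interval. This interval contains every $j$ for which both halves reach distance $R$ from that box. For each $j$ in it, both halves reach distance $\lceil R/2\rceil$ from that box. Translating the $j$-th box to the origin, we find
\begin{equation}\label{reduce}
W(R)\le\frac2\delta W^\circ(\lceil R/2\rceil)+\frac{2h}{\delta(1-h)}E\sum_a\Delta_a\one_{\{d(\gamma_a)\ge R\}}.
\end{equation}

\emph{Step 4: the estimate at a mixer.} Let $Q_0$ be a west mixer. Follow the path from each output until it reaches $R$, enters a trap, or arrives at an input. Let $Y$ be the number of these paths that reach $R$, and let $n$ be the number that do not end at an input. Then $Y\le A_R$ and $E(n|\text{traps})\ge N_m$. When paths are stopped only at traps, at least $n-Y$ outputs are free.

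Suppose $A_R\le1$ and $A_R^*\le1$. Then at most one piece has an initial part reaching $R$, and no excursion of this piece reaches $R$. By (M), the conditional probability, given the outside, that it is counted in $W^\circ(R)$ is at most $(2/n)\one_{\{Y=1\}}$.

Condition on the traps, and let $\mu$ be the conditional mean of $Y$. We may assume $\mu>0$. Apply Lemma \ref{nc} with $f=1/\mu$ at distance $R$, $f=1/2$ at nearer traps, and $f=1$ at inputs. This gives
\[
E\big[\mu^{-Y}2^{Y-n}\big]\le e^{1-N_m/2}.
\]
Distinguishing $n\ge N_m/2$ from $n<N_m/2$, we obtain $E[n^{-1};Y=1]\le C_0\mu/N_m$. We average over the traps, add the four sides, and use \eqref{two}. The result is
\begin{equation}\label{atmixer}
\delta^{-1}W^\circ(R)\le\frac{C_0}{N_m}T_h(R)+CT_{h/2}(R)^2.
\end{equation}

\emph{Step 5: conclusion.} Equations \eqref{diff}--\eqref{atmixer} give
\[
-(hD)'\le\Big(\frac14+\frac{C_0}{N_m}+C\sqrt h\Big)D+C+C\sum_RR^7T_{h/2}(R)^2.
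\]
By \eqref{Nm}, we can fix $m$ with $C_0/N_m\le1/12$. A path with $t$ edges visits at least $t/(2m^2)$ boxes. So Markov's inequality and subadditivity show that, for every $\varepsilon>0$, we have $T_{h/2}(R)\le\varepsilon$ whenever $R\ge C_\varepsilon\hl(1/h)$. By \eqref{doubling}, the last sum is at most $C_\varepsilon\hl(1/h)^8+C_0\varepsilon D(h)$. Taking $\varepsilon$ small, we find $h_0>0$ such that
\[
-(hD)'\le\tfrac12D+C\hl(1/h)^8\qquad(h\le h_0).
\]
Equivalently, $-(h^{3/2}D)'\le Ch^{1/2}\hl(1/h)^8$. For $s\ge h$ we have $\hl(1/s)^8\le(h/s)^2\hl(1/h)^8$. Integration therefore gives $D(h)\le C\hl(1/h)^8$.

Finally, suppose that $X$ moves farther than $2m(R+1)$ in $t\ge2$ steps. Then some path from an out-port reaches $R$ within $t$ steps, without returning to $Q_0$. For $h=1/t$, it avoids the traps with probability at least $1/4$. The required moment is thus at most $C(1+D(1/t))$.
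\end{proof}

\subsection{Independence of the past and the future}

\begin{proof}[Proof of Theorem \ref{clt}]
Put $Y_k(s)=(X_{s2^k}-X_0)/\hl(2^k)$. Lemma \ref{moment} gives $E|Y_k(s)-Y_k(s')|^8\le C|s-s'|^2$ for $|s-s'|\le1$. So the $Y_k$ are tight in $C(\R,\R^2)$. Let $Y$ be a subsequential limit of their laws given $\I$. It has stationary increments, and we claim that these are independent.

Let $U$ be a function of the restriction of a curve to a compact interval of negative times, Lipschitz in the uniform norm. Let $g$ be a Lipschitz function on $\R^2$. Assume $|U|,|g|\le1$ and fix $\lambda>0$. Put
\[
U_k=U(Y_k),\qquad V_k=\int_0^\infty\lambda e^{-\lambda s}g(Y_k(s))\,ds.
\]
We write $U_k(e),V_k(e)$ for the same quantities computed from the edge $e$. For $|c_k|\le1$, the function $F_k=U_k(V_k-c_k)$ satisfies $F_k\circ\Theta-F_k\to0$ uniformly. By Lemma \ref{ergodic} and the mean ergodic theorem,
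\begin{equation}\label{average}
E[F_k\varphi]=E[F_k|\I]\,E\varphi+o(1)
\end{equation}
for every bounded $\varphi$ vanishing off $\I$.

Let $E_m$ denote expectation when $Q_0$ is a west mixer. This law has bounded density with respect to $P$. Let $O$ be the set of free outputs when no path is stopped, and put $N=E_m|O|\ge N_m$. Let $O^*$ be the set of inputs at which no path from an output arrives. These are the first inputs of infinite trajectories, and $|O^*|=|O|$.

Mark edges independently with probability $\lambda2^{-k}$, and stop the paths from the outputs at marks and at inputs. Put $f=0$ at inputs, and $f=g(x/\hl(2^k))-c_k$ at a mark with position $x$. Choose $c_k\in[-1,1]$ so that the sum of the values of these paths has mean zero. By Corollary \ref{var}, its variance is at most $4N+o(1)$. Averaging over the marks gives
\[
E_m\Big|\sum_{a\in O}(V_k(a)-c_k)\Big|\le2\sqrt N+o(1).
\]
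For $i\in O^*$, the value $U_k(i)$ does not depend on $\pi$. Also $V_k(i)-V_k(a)\to0$, where $a$ is the last output on the trajectory of $i$. Hence (M) yields
\[
\Big|E_m\sum_{i\in O^*}U_k(i)(V_k(i)-c_k)\Big|\le2\sqrt N+o(1).
\]
By \eqref{average}, the left side is $N|E[F_k|\I]|+o(1)$. The same bound holds for $U=1$, with the same $c_k$. Therefore
\[
\limsup_k|\Cov(U_k,V_k|\I)|\le4/\sqrt{N_m}.
\]
Let $m\to\infty$. By uniqueness of Laplace transforms, $Y(s)$ is independent of $(Y(r))_{r\le0}$ for every $s>0$. Together with stationarity, this proves the claim.

Thus $Y$ is a continuous L\'evy process whose law is invariant under quarter turns. It is an isotropic Brownian motion, possibly with variance zero. Off $\I$ we have $Y_k\to0$. Uniform integrability and Brownian scaling now give
\[
\ell(2^{k+1})=\sqrt2\,\ell(2^k)+o(\hl(2^k)).
\]
Since $\ell(t)\ge c\sqrt t$, we have $\hl(2^k)=\ell(2^k)$ for infinitely many $k$. For large $k$, the last display shows that this equality passes from $k$ to $k+1$. So it holds for all large $k$, which proves (i) and (ii). The normalization $\rho\,E\max_{0\le s\le1}|Y(s)|=1$ determines the variance and proves (iii).
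\end{proof}

\section{Circuits and closing probabilities}

We now use planarity to close trajectories.

\begin{definition}
Let $t_R$ be the least power of two with $\ell(t_R)\ge R$. The diffusivity at scale $R$ is $K(R)=R^2/t_R$.
\end{definition}

We have $K\ge c$. By Theorem \ref{clt}(ii), $K(\ell(t))\asymp\ell(t)^2/t$. Moreover, for every $\varepsilon>0$ and all sufficiently large $R,R'$,
\begin{equation}\label{slow}
|\log K(R)-\log K(R')|\le C+\varepsilon|\log(R/R')|.
\end{equation}

\begin{theorem}\label{summable}
$\sum_{j\ge1}1/K(2^j)<\infty$.
\end{theorem}

A \emph{strand} of $\Lambda_R$ is the path from one of its in-ports until it leaves $\Lambda_R$. A \emph{circuit} is a portion of a path between two visits to one vertex that has nonzero winding number about $o$. A circuit in an annulus centred at $o$ shares a vertex with every lattice path crossing the annulus. We consider two types of strands.
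\begin{itemize}
\item A \emph{straight} strand crosses $\Lambda_R$ from left to right, at height between $0.3R$ and $0.4R$ above $o$.
\item A \emph{coiled} strand avoids $\Lambda_{R/100}$ and splits into consecutive parts $\beta_1,\beta_2$. The part $\beta_1$ contains a circuit in $\Lambda_{R/10}$. The part $\beta_2$ avoids $\Lambda_{R/10}$ and contains a circuit in $\Lambda_{R/2}$.
\end{itemize}

\begin{lemma}\label{counts}
For large $R$, the following statements hold.\\
(i) The maximal number of non-overlapping paths in $\Lambda_{4R}$ of diameter at least $R/4$ has mean at most $CK(R)$.\\
(ii) If edges are marked independently with probability $h$ and only paths with no mark in their interior are counted, this mean is at most $ChR^2(\ell(1/h)/R)^8$.\\
(iii) The expected numbers of straight and of coiled strands of $\Lambda_R$ are at least $cK(R)$.
\end{lemma}

\begin{proof}
Consider a path as in (i) with length in $(2^{k-1},2^k]$. From each of its edges, the trajectory moves at least $R/8$ within $2^k$ steps forwards or backwards. By Theorem \ref{clt}(i), the expected number of such paths is at most
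\[
CR^22^{-k}\min\{1,(\ell(2^k)/R)^8\}.
\]
Summing over $k$, with $\ell(s)\le C(s/t)^{1/4}\ell(t)$ for $s\le t$, proves (i). In (ii) each term gains a factor $Ce^{-ch2^k}$, and we use subadditivity for $2^k>1/h$.

For (iii), fix a smooth curve $\psi:[-1,1]\to\R^2$ of the required shape in the square $[-1,1]^2$. Take $\psi(0)$ inside the square and both ends outside it, and close each circuit by a transversal self-intersection. There is $\eta>0$ such that any lattice path uniformly within $\eta R$ of $o+R\psi$ has the same shape. By Theorem \ref{clt}(iii) and the full support of Wiener measure, there are on average at least $cR^2$ edges whose trajectories follow $o+R\psi$ this closely during the time interval $[-t_R,t_R]$. Each such edge lies on a strand of the required type with at most $2t_R+1$ edges.
\end{proof}

Let $M_R$ be the number of strands of $\Lambda_R$ that meet $\Lambda_{R/2}$. It depends only on the states outside $\Lambda_{R/2}$. By Lemma \ref{counts}(i) and Corollary \ref{var},
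\begin{equation}\label{MR}
EM_R^2\le CK(R)^2.
\end{equation}

\begin{lemma}\label{circuit}
Let $R$ be large, and let $\F$ be generated by the states in $\Lambda_{R/100}$. Let $\alpha$ be the path from a given edge with tail in $\Lambda_{R/100}$. Stop it when it closes, arrives at a given set of edges with heads in $\Lambda_{R/100}$, or leaves $\Lambda_R$. Let $L$ be the event that it leaves $\Lambda_R$. Let $L^\circ\subset L$ be the event that it also contains a circuit in $\Lambda_{R/2}\setminus\Lambda_{R/10}$. Then, for a constant $c_1>0$ depending only on $p$,
\[
P(L^\circ|\F)+P(L^c|\F)\ge c_1.
\]
\end{lemma}

\begin{proof}
Let $N\le M_R$ be the number of coiled strands. The ratio $N/M_R$, with $0/0=0$, is independent of $\F$. By the Cauchy--Schwarz inequality, Lemma \ref{counts}(iii) and \eqref{MR},
\[
E[N/M_R]\ge(EN)^2/EM_R^2\ge c.
\]

On $L$, switch $\alpha$ with a coiled strand $\beta$, taking $V=\Z^2$. The loop erasure of $\alpha$ meets the circuit of $\beta_1$ before leaving $\Lambda_{R/10}$. So the switching vertex lies in $\Lambda_{R/10}$, and hence on $\beta_1$. The new $\alpha$ contains $\beta_2$, so $L^\circ$ occurs. The value of $M_R$ is unchanged. The switch can be undone once we know the in-port of $\beta$, and there are at most $M_R$ possibilities for it. Therefore
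\[
CP(L^\circ|\F)\ge E[\one_LN/M_R|\F]\ge c-P(L^c|\F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{summable}]
Apply Lemma \ref{circuit} to the path $\alpha$ from $e_0$, and integrate over the event that it leaves $\Lambda_{R/100}$. The probability that it does so and later closes tends to zero. Hence $P(L^\circ)\ge c_1\rho/2$ for large $R$.

On $L^\circ$, let $\alpha^*$ be the part of the strand through $e_0$ that precedes $e_0$. Take $V=\Lambda_{R/2}\setminus\Lambda_{R/10}$. Then $\LE_V(\alpha^*)$ meets the circuit of $\alpha$, so we can switch the pair $(\alpha^*,\alpha)$. Afterwards $e_0$ lies on a closed trajectory contained in $\Lambda_R$ but not in $\Lambda_{R/10}$. Call this event $G_R$.

Again $M_R$ is unchanged, and there are at most $M_R$ possibilities for the in-port of $\alpha^*$. Thus
\[
P(G_R)\ge cE[\one_{L^\circ}/M_R]\ge\frac{cP(L^\circ)^2}{EM_R}\ge\frac{c}{K(R)}.
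\]
Only a bounded number of the events $G_{2^j}$ can occur together, and the theorem follows.
\end{proof}

We shall also need a law of resistances in series.

\begin{lemma}\label{series}
Let $Z_k$ be the expected number of out-ports of $\Lambda_r$ whose paths leave $\Lambda_{2^kr}$ before returning to $\Lambda_r$. For all large $r$ and all $k\ge1$,
\[
\frac1{Z_k}\le C\sum_{j=1}^k\frac1{K(2^jr)}.
\]
\end{lemma}

\begin{proof}
Let $A_k$ be the number of these out-ports, and put $R=2^kr$. Consider the straight strands of $\Lambda_{2R}$ and the three analogous families given by quarter turns. Let $H$ be the size of the smallest family. By Lemma \ref{counts}(iii) and Corollary \ref{var}, $P(H\le cK(R))\le4e^{-cK(R)}$.

Four strands, one from each family, separate $\Lambda_{R/2}$ from the boundary of $\Lambda_R$. So a lattice path between these two sets meets all members of at least one family.

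Exactly $A_k-A_{k+1}$ paths from $\Lambda_r$ leave $\Lambda_R$ and return to $\Lambda_r$ without leaving $\Lambda_{2R}$. Split such a path as $\alpha_1\alpha_2$ at its first exit from $\Lambda_R$, and let $V$ be the set of vertices not on $\alpha_1$. At least $H$ strands from our families meet $\LE_V(\alpha_2)$. The meeting points lie in $V$, since no vertex is passed three times.

Switch $\alpha_2$ with one of these strands. This leaves $\alpha_1$ unchanged. It produces a path from $\Lambda_r$ to the outside of $\Lambda_{2R}$ and a path in the opposite direction. Their starting edges determine the inverse switch. In any configuration there are $A_{k+1}$ such paths in each direction. Hence
\[
E[(A_k-A_{k+1})H]\le CEA_{k+1}^2\le C(Z_{k+1}^2+Z_{k+1}).
\]
Since $A_k\le M_R$, the event $\{H\le cK(R)\}$ contributes at most $C/K(R)$ to $Z_k$. Thus
\[
Z_k-Z_{k+1}\le C(Z_{k+1}^2+Z_{k+1}+1)/K(R).
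\]
If $Z_k\ge2$ and $r$ is large, this forces $Z_{k+1}\ge1$, and then $1/Z_{k+1}-1/Z_k\le3C/K(R)$. The coiled strands give $Z_1\ge cK(2r)$. By Theorem \ref{summable} and \eqref{slow}, $\sum_{j\ge1}1/K(2^jr)\to0$ as $r\to\infty$. So the condition $Z_k\ge2$ persists, and the lemma follows by induction.
\end{proof}

\section{Boundedness of the diffusivity}\label{growth}

This section proves the estimate that conflicts with Theorem \ref{summable}.

\begin{theorem}\label{bounded}
The function $K$ is bounded.
\end{theorem}

Mark the edges other than $e_0$ independently with probability $h$. Let $u$ and $v$ be the positions, relative to $X_0$, of the last mark before $e_0$ and the first mark after $e_0$ on its trajectory. Put $u=v=0$ if the trajectory has no mark. Define $S(h)=hE|v|^2$. By Theorem \ref{clt},
\begin{equation}\label{Sh}
E|u|^8=E|v|^8\le C\ell(1/h)^8,\qquad S(h)\asymp h\ell(1/h)^2\asymp K(\ell(1/h)).
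\end{equation}

Let $m_k$ be the expectation of $|X_k-X_0|^2$ on the event that the trajectory has more than $k$ edges. By stationarity,
\[
S(h)=\sum_kh^2(1-h)^{k-1}m_k,\qquad E|v-u|^2=\sum_k(k-1)h^2(1-h)^{k-2}m_k.
\]
It follows that
\begin{equation}\label{derivative}
S'(h)=2E|v|^2-E|v-u|^2=2E[u\cdot v].
\end{equation}

The next lemma bounds this correlation. The idea is that the paths leaving a box of suitable size can exchange their endpoints. So $v$ may be replaced by an average of many negatively correlated vectors.

\begin{lemma}\label{correlation}
There is a constant $M$ with the following property. Let $h$ be small, $\ell=\ell(1/h)$ and $\kappa=K(\ell)$. Then
\[
|E[u\cdot v]|\le C\ell^2w,\qquad\text{where }w=\sum_{j:\ \ell\kappa^{-M}\le2^j\le\ell\kappa^M}\frac1{K(2^j)}.
\]
\end{lemma}

\begin{proof}
By Theorem \ref{summable} and \eqref{slow}, $\kappa\to\infty$ and $\kappa=\ell^{o(1)}$ as $h\to0$. For fixed $M$, we have $K(R)=\kappa^{1+o(1)}$ uniformly for $\ell\kappa^{-M}\le R\le\ell\kappa^M$. So $w=\kappa^{-1+o(1)}$. Also $w\ge c/\kappa$, so errors of order $\ell^2/\kappa$ are acceptable.

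Put $r=\ell\kappa^{-M}$ and $r'=\ell\kappa^{-2}$. The probability that some edge meeting $\Lambda_{r'}$ is marked is at most $C\kappa^{-3}$. By \eqref{Sh} and H\"older's inequality, we may condition on there being no such mark. We do so for the rest of the proof. The conditioning does not affect $\omega$, and it at most doubles expectations of nonnegative variables. We may also measure positions from $o$ instead of $X_0$, at a cost $O(\ell)$.

\emph{Step 1: the paths leaving $\Lambda_r$.} Let $O$ be the set of out-ports of $\Lambda_r$ whose paths reach a mark before returning to $\Lambda_r$. For $a\in O$, let $\alpha_a$ be this path and $v_a$ the position of its final mark. Put $n=|O|$ and $\nu=En$.

By Lemma \ref{counts}(i), $\nu\le CK(r)$. By Lemma \ref{counts}(ii), for $R\ge\ell$ the expected number of paths from out-ports that leave $\Lambda_R$ before a mark or a return is at most $C\kappa(\ell/R)^6$. Apply Lemma \ref{series} with $2^kr\asymp\ell\kappa$. On average, all but $O(\kappa^{-5})$ of the out-ports counted there belong to $O$. We obtain
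\begin{equation}\label{nu}
\frac1\nu\le Cw,\qquad\nu=\kappa^{1+o(1)},\qquad E\sum_{a\in O}|v_a|^4\le C\ell^4(\nu+\kappa).
\end{equation}

\emph{Step 2: any two of these paths can be switched.} Let $p_0=\min\{p,1-p\}$. Generate $\omega$ by declaring each vertex \emph{fair} with probability $2p_0$. A fair vertex receives a uniform state, and any other vertex receives the more probable state. Let $V$ be the set of fair vertices. Switching at a vertex of $V$ preserves probabilities exactly. Given $\omega$, the vertices are fair independently, each with probability at least $p_0$.

Let $B$ be the event that, for some distinct $a,b\in O$, the paths $\LE_V(\alpha_a)$ and $\alpha_b$ share no vertex of $V$. We claim that for large $M$,
\begin{equation}\label{bad}
P(B)\le\kappa^{-10}.
\end{equation}

Put $R_i=2\cdot100^ir$, and let $q$ be the largest index with $R_q\le r'$. Let $A$ be the number of out-ports whose paths leave $\Lambda_{2r}$ before returning. Then $n\le A$ and $EA\le\kappa^2$. Let $k_b$ be the number of indices $1\le i\le q$ for which the path from $b$ has a circuit in $\Lambda_{R_i/2}\setminus\Lambda_{R_i/10}$ before leaving $\Lambda_{R_i}$. Applying Lemma \ref{circuit} successively at the scales $R_q,\dots,R_1$ gives
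\[
E\sum_{b\in O}(1-p_0)^{k_b}\le(1-p_0c_1)^qEA.
\]

Given $\omega$ and the marks, $\LE_V(\alpha_a)$ depends only on the fairness of the vertices passed twice by $\alpha_a$. It meets $\alpha_b$ in at least $k_b$ vertices, none of which is of that kind. So the pair $(a,b)$ fails with conditional probability at most $(1-p_0)^{k_b}$. Therefore
\[
P(B)\le P(A>\kappa^{13})+\kappa^{15}(1-p_0c_1)^q.
\]
Since $q\ge c(M-2)\log\kappa$, this proves \eqref{bad}. We now fix $M$.

\emph{Step 3: averaging.} Let $J$ be the event that the trajectory of $e_0$ has a mark. Then $P(J)\ge\rho$, and on $J$ we have $v=v_{a_0}$ for some $a_0\in O$. Switching $\alpha_a$ and $\alpha_b$ exchanges $v_a$ and $v_b$. It preserves the interior of $\Lambda_r$ and all paths that arrive at $\Lambda_r$ from a mark or from $\Lambda_r$. In particular it preserves $J$, $O$, $a_0$ and $u$.

Let $W$ be a variable preserved by these switches, and let $g$ be a function on $\R^2$. Write $g(v)-n^{-1}\sum_bg(v_b)$ as $n^{-1}\sum_b(g(v_{a_0})-g(v_b))$. Terms for which the pair $(a_0,b)$ can be switched cancel in expectation. Hence
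\begin{equation}\label{exchange}
\Big|E\Big[W\Big(g(v)-\frac1n\sum_{b\in O}g(v_b)\Big);J\Big]\Big|\le2E\Big[|W|\max_{b\in O}|g(v_b)|;B\Big].
\end{equation}
In each use below, the right side is $O(\ell^2/\kappa)$ by H\"older's inequality, \eqref{Sh}, \eqref{nu} and \eqref{bad}.

Put $\bar v=n^{-1}\sum_av_a$, with $\bar v=0$ if $n=0$. Define $\bar u$ in the same way from the backward paths. Apply \eqref{exchange} coordinatewise with $W=u$, and then its time reversal with $W=\bar v$. This gives
\[
E[u\cdot v;J]=E[\bar u\cdot\bar v;J]+O(\ell^2/\kappa).
\]
By (S1), $|\bar u|$ and $|\bar v|$ have the same law. It remains to prove that $E|\bar v|^2\le C\ell^2/\nu$.

\emph{Step 4: the size of the average.} Put $\mu=E\sum_a|v_a|^2$. We first show that $\mu\le C\ell^2\nu$. We may assume $\mu\ge\ell^2\nu$. By Corollary \ref{var}, \eqref{nu} and Chebyshev's inequality, we have $\sum_a|v_a|^2\ge\mu/2$ and $n\le2\nu$ with probability $1-o(1)$. Taking $W=1$ and $g=|\cdot|^2$ in \eqref{exchange}, we obtain
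\[
\frac{\rho\mu}{8\nu}\le E\Big[\frac1n\sum_a|v_a|^2;J\Big]\le E[|v|^2;J]+O(\ell^2/\kappa)\le C\ell^2.
\]

Next, $E\sum_av_a=0$ by rotation invariance. So Corollary \ref{var} gives $E|\sum_av_a|^2\le\mu$. It also gives $P(n\le\nu/2)\le e^{-\nu/8}$. Consequently
\[
E|\bar v|^2\le\frac{4\mu}{\nu^2}+E\Big[\max_a|v_a|^2;n\le\nu/2\Big]\le\frac{C\ell^2}\nu.
\]
Together with \eqref{nu}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Put $\lambda_i=\log K(2^i)$. By Theorem \ref{summable} and \eqref{Sh}, $\lambda_i\to\infty$, and $\log\log S(h)$ is defined for small $h$. Suppose $2^i\le\ell(1/h)<2^{i+1}$. Then \eqref{Sh}, \eqref{derivative} and Lemma \ref{correlation} give
\[
\Big|\frac{d\log\log S}{d\log h}\Big|\le\frac C{\lambda_i}\sum_{j:\ |j-i|\le M'\lambda_i}\frac1{K(2^j)}
\]
for a constant $M'$. By Theorem \ref{clt}(ii), each $i$ corresponds to an interval of $\log h$ of bounded length.

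If $i$ is large and $|j-i|\le M'\lambda_i$, then \eqref{slow} gives $|\lambda_j-\lambda_i|\le\lambda_i/2$. So a given $j$ occurs for at most $C\lambda_j$ values of $i$, each time with coefficient at most $C/\lambda_j$. The total variation of $\log\log S$ near $h=0$ is therefore at most $C\sum_j1/K(2^j)$, which is finite. Thus $S$ is bounded near $0$. By \eqref{Sh} and \eqref{slow}, $K$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\rho>0$, then Theorems \ref{summable} and \ref{bounded} both hold, and they contradict each other. Hence $\rho=0$. Every edge is a translate by $2\Z^2$ of a possible value of $e_0$, and there are countably many edges. So almost surely all trajectories are closed.
\end{proof}

\section{Application to quantum network models}

We finish with a consequence for the class C network model on the Manhattan lattice \cite{BCC,BOC}. Each edge carries a copy of $\mathbb{C}^2$. The unitary evolution $\mathcal U$ rotates the spin on each edge by an independent Haar element of $SU(2)$. It then scatters at each vertex by a real orthogonal matrix, with amplitude $\sqrt{1-p}$ for going straight and $\pm\sqrt p$ for turning.

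Let $G(e,e;z)$ be the $2\times2$ diagonal block of $(1-z\,\mathcal U)^{-1}$ at an edge $e$, and let $L_e$ be the length of the pinball trajectory of $e$. Beamond, Cardy and Chalker \cite{BCC} proved that
\begin{equation}\label{BCC}
E\operatorname{tr}G(e,e;z)=2-\sum_{k\ge1}P(L_e=k)z^{2k}\qquad(|z|<1).
\end{equation}
Each Taylor coefficient involves only a bounded neighbourhood of $e$, so the identity holds on the infinite lattice. The density of states is the probability measure $\mathcal N$ on $(-\pi,\pi]$ determined by
\[
\int\frac{\mathcal N(d\theta)}{1-ze^{i\theta}}=\frac12E\operatorname{tr}G(e,e;z).
\]

\begin{corollary}
For every $0<p\le1$, we have $\mathcal N([-\varepsilon,\varepsilon])=o(\varepsilon)$ as $\varepsilon\to0$.
\end{corollary}

\begin{proof}
For $0<s<1$, equation \eqref{BCC} gives
\[
\int\frac{1-s^2}{|1-se^{i\theta}|^2}\,\mathcal N(d\theta)=1-\sum_{k\ge1}P(L_e=k)s^{2k}.
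\]
By Theorem \ref{main}, the right side tends to $0$ as $s\to1$. For $s=1-\varepsilon$, the integrand is at least $c/\varepsilon$ on $[-\varepsilon,\varepsilon]$.
\end{proof}

At $p=0$ the measure $\mathcal N$ is uniform. Arbitrarily weak scattering therefore makes the density of states vanish at zero energy.

\begin{thebibliography}{99}
\small

\bibitem{BCC}
E.~J. Beamond, J.~Cardy and J.~T. Chalker.
Quantum and classical localization, the spin quantum Hall effect, and generalizations.
\emph{Phys. Rev. B}, 65:214301, 2002.

\bibitem{BOC}
E.~J. Beamond, A.~L. Owczarek and J.~Cardy.
Quantum and classical localization and the Manhattan lattice.
\emph{J. Phys. A}, 36:10251, 2003.

\bibitem{Cardy}
J.~Cardy.
Quantum network models and classical localization problems.
arXiv:1004.3198, 2010.

\bibitem{Spencer}
T.~Spencer.
Duality, statistical mechanics, and random matrices.
\emph{Current Developments in Mathematics}, 2012.

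\bibitem{Grimmett}
G.~R. Grimmett.
Selected problems in probability theory.
arXiv:2205.07318, 2022.

\bibitem{Li}
L.~Li.
On the Manhattan pinball problem.
\emph{Electron. Commun. Probab.}, 26:1--11, 2021.

\bibitem{LiCyl}
L.~Li.
Polynomial bound for the localization length of Lorentz mirror model on the 1D cylinder.
arXiv:2010.05900, 2020.

\bibitem{Ryan}
K.~Ryan.
The Manhattan and Lorentz mirror models: a result on the cylinder with low density of mirrors.
arXiv:2010.03609, 2020.

\bibitem{GH}
J.~Gu and Q.~Hao.
Boundary parity in the mirror model on the Manhattan lattice.
arXiv:2609.19498, 2026.

\bibitem{Klippel}
A.~Klippel.
Infinite cycles and the Poisson--Dirichlet law for random interchange.
arXiv:2612.42698, 2026.

\bibitem{Fomin}
S.~Fomin.
Loop-erased walks and total positivity.
\emph{Trans. Amer. Math. Soc.}, 353:3563--3583, 2001.

\bibitem{Lawler}
G.~F. Lawler.
A self-avoiding random walk.
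\emph{Duke Math. J.}, 47:655--693, 1980.

\bibitem{LS}
R.~Lyons and O.~Schramm.
Indistinguishability of percolation clusters.
\emph{Ann. Probab.}, 27:1809--1836, 1999.

\end{thebibliography}

\end{document}
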